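\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Conjecture}{Conjecture}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newcommand{\eps}{\varepsilon}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\title{Graceful labelings of large planar graphs and of almost all cubic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph with $m$ edges is graceful if its vertices can be given distinct labels from $\{0,1,\ldots,m\}$ so that the differences along its edges are $1,2,\ldots,m$. In 1967, Rosa showed that this is impossible when all degrees are even and $m\equiv1,2\pmod 4$. We prove that there is no other obstruction for large connected planar graphs with bounded degrees and minimum degree at least three, provided that they are $3$-colorable or have average degree at least a constant greater than four. This includes triangulations, triangle-free graphs and cubic graphs. We also prove that every large connected cubic graph with few short odd cycles is graceful. In particular, almost all cubic graphs are graceful.

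Both results come from a general theorem on graphs of bounded degree, which turns approximate labelings by real numbers into exact graceful labelings. No computer search is needed.
\end{abstract}

\section{Introduction}\label{sec:intro}

All graphs are finite and simple. The numbers of vertices and edges of a graph $G=(V,E)$ are denoted by $n$ and $m$. We write $[t]=\{1,\ldots,t\}$, while $[a,b]$ is a real interval. The notation $a\ll b$ means that $a>0$ is sufficiently small in terms of $b$.

\begin{Definition}
A \emph{graceful labeling} of $G$ is an injection $f:V\to\{0,1,\ldots,m\}$ for which the \emph{differences} $|f(u)-f(v)|$, $uv\in E$, are $1,2,\ldots,m$. A graph with such a labeling is \emph{graceful}.
\end{Definition}

A graceful labeling is the graph version of a perfect difference family, and its translates modulo $2m+1$ decompose $K_{2m+1}$ into copies of $G$ \cite{Rosa}. Perfect difference families with block size four correspond to windmills formed by copies of $K_4$. Bermond \cite{Bermond} conjectured that these windmills are graceful when there are at least four copies, and Liu, Feng, Wang and Zhang \cite{LFWZ} recently proved this. Behind that conjecture lies the question of Rosa \cite{Rosa} and Golomb \cite{Golomb}: which graphs are graceful? There is one classical arithmetic obstruction.

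\begin{Proposition}\label{prop:rosa}{\rm\cite{Rosa}}
If $G$ is graceful, then $G$ has a vertex of odd degree or $m\equiv0,3\pmod4$.
\end{Proposition}

We call this \emph{Rosa's condition}. It is known to be sufficient for many explicit families, each treated by its own construction (see \cite{Gallian}). General methods have been developed mainly for trees. Adamaszek, Allen, Grosu and Hladk\'y \cite{AAGH} and Letzter, Pokrovskiy and Williams \cite{LPW} found approximately graceful labelings of large trees. Exact labelings of large trees by elements of a finite group were obtained by Montgomery, Pokrovskiy and Sudakov \cite{MPS} and by M\"uyesser and Pokrovskiy \cite{MP}. Here we obtain exact graceful labelings for broad classes of graphs with minimum degree at least three.

\subsection{Planar graphs}

Graceful planar graphs in the literature include wheels, grids and prisms \cite{FG,Gallian}. Our first result requires no such regularity of structure.

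\begin{Theorem}\label{thm:planar}
For all $\Delta$ and $\kappa>0$ there is an $n_0$ with the following property. Let $G$ be a connected planar graph with $n\geq n_0$ vertices and all degrees between $3$ and $\Delta$. Suppose that $G$ is $3$-colorable or has average degree at least $4+\kappa$. Then $G$ is graceful if and only if it satisfies Rosa's condition.
\end{Theorem}

A class of graphs is \emph{hyperfinite} if for every $\eta>0$ there is a $K$ such that each member can be split into parts of at most $K$ vertices with at most $\eta n$ edges between different parts. By the separator theorems \cite{AST,LT}, the graphs of bounded degree in any proper minor-closed class form a hyperfinite class. Theorem \ref{thm:planar} therefore follows from the four color theorem and the next result.

\begin{Theorem}\label{thm:hyper}
Let $\kappa>0$, and let $\mathcal G$ be a hyperfinite class of connected graphs with all degrees between $3$ and $\Delta$. Suppose that each member is $3$-colorable, or is $4$-colorable and has average degree at least $4+\kappa$. Then every sufficiently large $G\in\mathcal G$ that satisfies Rosa's condition is graceful.
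\end{Theorem}

\subsection{Cubic graphs}

Cubic graphs always satisfy Rosa's condition. Kotzig and Turgeon \cite{KT} showed that a disjoint union of two or more copies of $K_4$ is not graceful, and the following conjecture is attributed to them.

\begin{Conjecture}\label{conj:cubic}
Every connected cubic graph is graceful.
\end{Conjecture}

It has been verified for special families, such as prisms \cite{FG} and some generalized Petersen graphs \cite{Vietri}. By Brooks' theorem, Theorem \ref{thm:hyper} confirms it for all large members of any hyperfinite class. A typical cubic graph, however, is an expander. Our second result covers this case.

\begin{Theorem}\label{thm:cubic}
There are constants $c>0$, $k_0$ and $n_0$ such that a connected cubic graph with $n\geq n_0$ vertices is graceful whenever at most $cn$ of its vertices lie on odd cycles of length at most $k_0$. In particular, all large connected bipartite cubic graphs are graceful, and the proportion of graceful graphs among the cubic graphs on $[n]$ tends to $1$ as the even number $n$ tends to infinity.
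\end{Theorem}

\subsection{Organization of this paper}

Section \ref{sec:real} constructs some random labelings by real numbers. Section \ref{sec:flex} defines flexible graphs, states that large flexible graphs satisfying Rosa's condition are graceful, and deduces Theorems \ref{thm:hyper} and \ref{thm:cubic}. That statement is proved in Section \ref{sec:exact}. Section \ref{sec:app} lists consequences for particular families. Section \ref{sec:end} discusses the limits of the results.

\section{Direct constructions of real labelings}\label{sec:real}

A \emph{placement} of a graph is a map $\phi$ from its vertices to $[0,1]$. We call $\phi(v)$ the \emph{position} of $v$ and $|\phi(u)-\phi(v)|$ the \emph{length} of an edge $uv$. The \emph{edge density} of a random placement is the sum of the probability densities of all edge lengths. Its \emph{vertex density} is the corresponding sum for the positions. The real analogue of a graceful labeling is a random placement with constant edge density $m$ and vertex density at most $m$.

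As in the layered difference families of \cite{LFWZ}, we begin with points that move linearly with a parameter, so that each difference sweeps out an interval.

\begin{Lemma}\label{lem:linear}
Let $(V_1,V_2,V_3,V_4)$ be a random proper coloring of a graph. Put
$$\alpha=\mathbb E\,e(V_1,V_4),\qquad \beta=\mathbb E\,e(V_2,V_3),\qquad \gamma=\mathbb E\,[e(V_1,V_2)+e(V_3,V_4)],$$
and let $n_1=\mathbb E|V_1\cup V_4|$ and $n_2=\mathbb E|V_2\cup V_3|$. Suppose that $c=\gamma=0$, or that $0<c<1$ and
\begin{equation}\label{eq:balance}
\frac{\alpha}{1-c}=\frac{\beta}{1+c}+\frac{\gamma}{c}.
\end{equation}
Then there is a random placement with constant edge density and with vertex density at most
$$\max\Big\{\frac{n_1}{1-c}+\frac{n_2}{1+c},\ \frac{2n_2}{1+c}\Big\}.$$
If $c\leq3/4$, then each position has density at most $4$.
\end{Lemma}

\begin{proof}
Let $a=(1-c)/2$ and $b=(1+c)/2$, and choose $t$ uniformly from $[0,1]$. Place the four classes at
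$$at,\qquad bt,\qquad 1-bt,\qquad 1-at,$$
and then apply $x\mapsto1-x$ with probability $1/2$. The lengths counted by $\alpha$ are uniform on $[c,1]$, and those counted by $\gamma$ are uniform on $[0,c]$. Those counted by $\beta$ have density $2/(1+c)$ on $[0,c]$ and $1/(1+c)$ on $[c,1]$. All other lengths are uniform on $[0,1]$. Hence the edge density is constant. The first term of the maximum is the vertex density outside $[a,b]$, and the second is the vertex density on $[a,b]$. A single position has density at most $\max\{1/(1-c),2\}$.
\end{proof}

\begin{Lemma}\label{lem:main-real}
Let $\eps\ll1/\Delta$. Let $G$ have all degrees between $3$ and $\Delta$, and be $3$-colorable, or $4$-colorable with average degree at least $4+\kappa$. If $|U|\leq\eps m$, then $G-U$ has a random placement with constant edge density and with vertex density at most $\max\{0.95,4/(4+\kappa)\}m$, in which each position has density at most $4$.
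\end{Lemma}

\begin{proof}
Let $m_0=e(G-U)$. In the second case, permute the four color classes at random. Then $\alpha=\beta=m_0/6$, $\gamma=m_0/3$ and $n_1=n_2\leq n/2$. Thus \eqref{eq:balance} holds with $c=1/\sqrt2$, and the vertex density is at most $2n\leq4m/(4+\kappa)$.

In the first case, choose one of the three color classes $Z$ of $G-U$ at random, and call the others $V_1$ and $V_4$. Put $z\in Z$ in $V_2$ if it has no more neighbors in $V_1$ than in $V_4$, and in $V_3$ otherwise. Then $\alpha=m_0/3$, $\beta=0$ and $\gamma\leq\alpha$. At least $4n-2m$ vertices of $G$ have degree $3$, so
$$3\gamma\leq\sum_{v}\lfloor\deg(v)/2\rfloor\leq2m-2n.$$
With $g=\gamma/\alpha\in[0,1]$ we obtain $n/m\leq\min\{2/3,\,1-g/2+\Delta\eps\}$. Take $c=g/(1+g)$. The second term in Lemma \ref{lem:linear} is at most $4m/9$, and the first is at most
$$\frac n3(1+g)\Big(2+\frac1{1+2g}\Big).$$
This increases with $g$, so it is at most $170m/189<0.9m$ for $g\leq2/3$. For $g\geq2/3$ we have $(1-g/2)(1+g)\leq10/9$ and $2+1/(1+2g)\leq17/7$, which gives the bound $170m/189+2\Delta\eps m$.
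\end{proof}

The next construction can also produce densities that are not exactly constant. Put $\eps_0=10^{-7}$, and let $\mathcal Q$ be the set of probability densities $q$ on $[0,1]$ with $\|q-1\|_\infty\leq\eps_0$.

\begin{Lemma}\label{lem:quad}
For each $q\in\mathcal Q$ there is a random point $(x_1,x_2,x_3,x_4)\in[0,1]^4$ such that every $|x_i-x_j|$ with $i\neq j$ has density $q$, and every $x_i$ has density bounded by an absolute constant. Its law depends affinely on $q$.
\end{Lemma}

\begin{proof}
For $0<y\leq1$ and $s$ uniform on $[0,y]$, let
$$Q_y=\Big(\frac{1-y}2,\frac{1+y}2,\frac{1-s}2,\frac{1+s}2\Big).$$
One of its six distances is $y$, and the other five have total density $5/y$ on $[0,y]$. For $0\leq y\leq1/8$ and $s$ uniform on $[0,1/8]$, let
$$Q'_y=(s,\ s+y,\ 3/8+2s,\ 5/8+3s).$$
One distance is $y$, and each of the other five is at least $1/4$ and has density at most $8$.

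Give $Q'_y$ the weight $6(q(y)-1+\eps_0)\,dy$, and subtract the resulting total density of distances from $6q$. The remainder $r$ equals $r_0=6(1-\eps_0)$ on $[0,1/8]$ and is within $72\eps_0$ of $r_0$ everywhere. The equation
$$w(x)+5\int_x^1\frac{w(y)}y\,dy=r(x)$$
has the solution $w(x)=r(x)-5x^5\int_x^1r(y)y^{-6}\,dy$. It satisfies $|w(x)-r_0x^5|\leq144\cdot8^5\eps_0x^5$, so $0\leq w(x)\leq7x^5$. Give $Q_y$ the weight $w(y)\,dy$. The six distances now have total density $6q$, so the total weight is $1$. The bound on $w$ shows that the coordinates have bounded densities. Finally, permute the coordinates at random.
\end{proof}

\section{Flexible graphs}\label{sec:flex}

To make a real labeling exact, we shall label a small set of vertices in advance. The following definition asks that the remaining vertices can accommodate this.

\begin{Definition}\label{def:flex}
A graph $G$ is \emph{$(\eps,\eta)$-flexible} if the following holds for every $U\subseteq V$ with $|U|\leq\eps m$, every $\phi_0:U\to[0,1]$, and every probability density $p$ on $[0,1]$ with $\|p-1\|_\infty\leq\eps$. The map $\phi_0$ extends to a placement of $G$ such that, for every interval $I\subseteq[0,1]$,
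\begin{enumerate}
\item[{\rm(F1)}] of the $m'$ edges not contained in $U$, at most $m'\int_Ip+\eta m$ have length in $I$;
\item[{\rm(F2)}] at most $(1-\eps)m|I|+\eta m$ vertices outside $U$ have position in $I$.
\end{enumerate}
\end{Definition}

\begin{Theorem}\label{thm:transfer}
For all $\Delta$ and $\eps>0$ there is an $\eta>0$ with the following property. Every sufficiently large connected $(\eps,\eta)$-flexible graph that has all degrees between $3$ and $\Delta$ and satisfies Rosa's condition is graceful.
\end{Theorem}

This theorem is proved in Section \ref{sec:exact}. To apply it, we need only compute expectations.

\begin{Lemma}\label{lem:conc}
Fix $\eta$, $K$, $\Delta$ and $\eps<1$, and let $G$ be large with maximum degree at most $\Delta$. Suppose that $\phi_0$ has a random extension which is independent on the classes of a partition of $V\setminus U$ into sets of size at most $K$. If {\rm(F1)} and {\rm(F2)} hold in expectation with $\eta/2$ in place of $\eta$, then some outcome satisfies {\rm(F1)} and {\rm(F2)}.
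\end{Lemma}

\begin{proof}
Each count has variance $O(m)$. By Chebyshev's inequality, in some outcome the counts are within $\eta m/4$ of their means for all closed intervals whose ends are multiples of $1/\lceil20/\eta\rceil$. Any other interval is contained in one of these that is at most $\eta/10$ longer.
\end{proof}

\subsection{Hyperfinite classes}

\begin{proof}[Proof of Theorem \ref{thm:hyper}]
Choose $\eps\ll\theta\ll\kappa,1/\Delta$, and take $\eta$ from Theorem \ref{thm:transfer}. Split $G$ into parts of bounded size with at most $\eta m/2$ edges between parts. Let $U,\phi_0,p$ be as in Definition \ref{def:flex}, let $m_0=e(G-U)$, and fix a proper $4$-coloring of $G$.

Given $q\in\mathcal Q$, place the vertices outside $U$ as follows, independently for each part. With probability $1-\theta$, use the restriction of a fresh copy of the placement in Lemma \ref{lem:main-real}. With probability $\theta$, draw $(x_1,\ldots,x_4)$ from Lemma \ref{lem:quad} and place color $i$ at $x_i$. By the choice of $\theta$, the vertex density is at most $(1-\eps)m$.

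If every edge of $G-U$ lay inside a part, the edge density of $G-U$ would be $m_0(1-\theta+\theta q)$. The edges between parts cause an error of at most $\eta m/2$ in any count. The edges between $U$ and $V\setminus U$ have a total density $B_q$ which is affine in $q$. Since each position outside $U$ has bounded density, $\|B_q\|_\infty=O(\Delta\eps m)$. Thus (F1) holds in expectation, with error $\eta m/2$, if $q$ is a fixed point of
$$\Psi(q)=1+\frac{m'p-m_0-B_q}{\theta m_0}.$$
We have $\int\Psi(q)=1$ and $\|\Psi(q)-1\|_\infty\leq\eps_0/2$ for all $q\in\mathcal Q$. An affine map sending a ball into the concentric ball of half the radius is a contraction, so a fixed point exists. Now apply Lemma \ref{lem:conc} and Theorem \ref{thm:transfer}.
\end{proof}

\subsection{Cubic graphs with few short odd cycles}

In an expander, the edges between parts cannot be ignored. Their lengths follow a convolution, and we let the edges inside the parts compensate for it.

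\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Choose $\eps\ll\sigma\ll\xi\ll1$ and take $\eta$ from Theorem \ref{thm:transfer}. Let $k=\lceil1/\eps\rceil$, $k_0=3k$ and $c\ll\eta,1/k$. Implied constants in this proof are absolute. Let $U,\phi_0,p$ be as in Definition \ref{def:flex}.

The graph $G$ has a spanning tree with at least $n/4$ leaves \cite{KW}. Let $Y$ be a set of $\lfloor\sigma m\rfloor$ such leaves that is independent in $G$. Then $G-Y$ is connected. Partition a spanning tree of $G-Y$ into subtrees of order between $k$ and $3k$, called \emph{parts}. (Root it at a leaf, repeatedly cut off a minimal branch of order at least $k$, and merge the remainder with an adjacent part.) Give each subtree its bipartition. An edge inside one class of a part closes an odd cycle of length at most $k_0$, so there are at most $9kcn\leq\eta m/2$ such edges. We count them as if they joined opposite classes, which is within the error allowed by Lemma \ref{lem:conc}.

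Let $S=V\setminus(Y\cup U)$. Suppose that $G[S]$ has $m_1$ edges inside parts and $m_2$ edges between parts. Since $m_1\geq(1-1/k)(n-|Y|)-3|U|$ and $n=2m/3$,
\begin{equation}\label{eq:m1}
|S|\leq m_1+4\eps m\qquad\text{and}\qquad\lambda:=m_2/m_1\leq1/2+O(\sigma).
\end{equation}

\emph{The placement.} Let $\mathcal F$ be the set of probability densities $f$ on $[0,1]$ with $0.1\leq f\leq1.6$ and $\|f\|_2^2\leq1.3$. Given $f\in\mathcal F$, each part independently draws $x$ with density $f$ and puts its two classes at $(1-x)/2$ and $(1+x)/2$ in random order. These positions have density $\pi(z)=f(|2z-1|)$. For each $y\in Y$ fix a neighbor $y'$, and let $z$ be the position just given to $y'$. Put $y$ at $1-2z$ if $z\leq1/4$, at $2-2z$ if $z\geq3/4$, and otherwise at a uniform point of $[1/4,3/4]$. Finally, move the vertices of $U$ to their prescribed positions.

An edge of $G[S]$ between parts has length density $\mu_f(x)=2\int\pi(z)\pi(z+x)\,dz$. Each edge contained in neither $S$ nor $U$ has bounded length density, so the total density $B_f$ of these edges is $O(\sigma m)$. The edges $yy'$ alone give
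\begin{equation}\label{eq:B}
B_f(x)\geq(\sigma-O(\eps))\,m\cdot\frac23f\Big(\frac{1+2x}3\Big)\qquad(x\geq1/4).
\end{equation}

\emph{Condition {\rm(F1)}.} We need a fixed point of
\begin{equation}\label{eq:Psi}
\Psi(f)=\frac{m'p-m_2\mu_f-B_f}{m_1}=1-\lambda(\mu_f-1)+O(\sigma).
\end{equation}
Note that $\int\Psi(f)=1$ and $\|\pi\|_2=\|f\|_2$. By the Cauchy--Schwarz inequality, $\mu_f\leq2.6$. The sharp Hausdorff--Young inequality \cite{Beckner} states that $\|\widehat\pi\|_4^4\leq\frac4{3\sqrt3}\|\pi\|_{4/3}^4$. Together with H\"older's inequality, it gives
$$\|\mu_f\|_2^2=2\|\widehat\pi\|_4^4\leq\frac8{3\sqrt3}\|\pi\|_1^2\|\pi\|_2^2<2.01.$$
Hence $0.19\leq\Psi(f)\leq1.51$ and $\|\Psi(f)\|_2^2\leq1+1.01\lambda^2+O(\sigma)<1.3$, so $\Psi(\mathcal F)\subseteq\mathcal F$. The set $\mathcal F$ is convex and weakly compact in $L^2$. Integrating $\Psi(f)$ against a bounded function gives a constant plus integrals of bounded functions against $f$ and $f\otimes f$. Thus $\Psi$ is weakly continuous on $\mathcal F$, and it has a fixed point $f$ by the Schauder--Tychonoff theorem.

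\emph{Condition {\rm(F2)}.} Let $D(z)$ be the vertex density of $V\setminus U$, and put $x=|2z-1|$. Then $D(z)=|S|f(x)+D_Y(z)$, where $Y$ contributes $D_Y=O(\sigma m)$. If $m_2\leq m/4$, then $m_1\geq0.74m$, so $f\leq1.36$ and $D\leq0.92m$. Suppose that $m_2>m/4$. By \eqref{eq:m1} and \eqref{eq:Psi},
$$D(z)\leq m-m_2\mu_f(x)-B_f(x)+D_Y(z)+O(\eps m).$$
The bounds on $f$ give $0.02(1-x)\leq\mu_f(x)\leq6(1-x)$. Hence $D(z)\leq m-\xi m/200+O(\sigma m)$ when $x\leq1-\xi$. On $[1-\xi,1]$, equation \eqref{eq:Psi} gives $f=1+\lambda+O(\xi)$. For $x>1-\xi$ we have $D_Y(z)\leq\frac12\sigma mf((1+x)/2)$, so \eqref{eq:B} yields
$$D(z)\leq m-\Big(\frac23-\frac12\Big)(1+\lambda)\sigma m+O(\xi\sigma m)\leq m-\sigma m/7.$$
In all cases $D\leq(1-\eps)m$. Lemma \ref{lem:conc} and Theorem \ref{thm:transfer} show that $G$ is graceful.

The last assertion follows because a random cubic graph is connected with probability tending to $1$, and its expected number of cycles of any fixed length is bounded \cite{Bollobas}.
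\end{proof}

\section{Existence of graceful labelings for flexible graphs}\label{sec:exact}

We now prove Theorem \ref{thm:transfer}. The largest differences can arise in very few ways, so we cover them first. Next we build an absorber, using the distributive absorption method of Montgomery \cite{Montgomery}, which was applied to differences in \cite{MPS}. Flexibility then allows us to label nearly all remaining vertices, and the absorber completes the labeling. Choose
$$1/m\ll\eta\ll\tau\ll\rho_4\ll\rho_3\ll\rho_2\ll1/\ell\ll\rho_1\ll\rho_0\ll\eps,1/\Delta,$$
where $\ell$ and $1/\tau$ are integers. Constants in $O(\cdot)$ depend only on $\Delta$, while those in $O_\tau(\cdot)$ may also depend on $\tau$.

\subsection{Preliminaries}

We use two known results. In a hypergraph with nonnegative weights on its edges, the \emph{load} of a set of points is the total weight of the edges containing it.

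\begin{Lemma}\label{lem:kahn}{\rm\cite{Kahn}}
For all $k$ and $\tau>0$ there is a $\delta>0$ with the following property. Suppose that all edges of a weighted hypergraph have size at most $k$, every point has load at most $1$, and every pair of points has load at most $\delta$. Then it has a matching whose size is at least $1-\tau$ times the total weight.
\end{Lemma}

\begin{Lemma}\label{lem:template}{\rm\cite{Montgomery}}
For all large $k$ there is a bipartite graph of maximum degree at most $100$, with classes $X$ and $Y\cup Z$, where $|X|=3k$ and $|Y|=|Z|=2k$, such that $X$ has a perfect matching to $Y\cup Z'$ for every $k$-subset $Z'$ of $Z$.
\end{Lemma}

We regard the labels $\{0,\ldots,m\}$ and the differences $[m]$ as disjoint sets. Suppose that each of their elements is put independently into one of boundedly many classes. A \emph{test} on an integer $x$ requires the label $ax+b$, or the difference $ax+b$, to lie in a given class. Here $a\in\{\pm1,\pm2\}$ and $b\in\mathbb Z$. Tests are \emph{distinct} if no two label tests, and no two difference tests, use the same function $ax+b$. Put $s=10\Delta+200$.

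\begin{Lemma}\label{lem:typical}
With probability $1-o(1)$, the following holds for every set of at most $s$ distinct tests and every interval $I$ of integers on which they are defined. The number of $x\in I$ passing all the tests is within $m^{2/3}$ of $\sum_{x\in I}\prod_T\Pr(x\text{ passes }T)$.
\end{Lemma}

\begin{proof}
For all but $O(1)$ values of $x$, the tests concern different elements and are independent. Changing the class of one element changes the count by at most $s$. Apply the bounded differences inequality and a union bound over the $O(m^{s+2})$ choices of functions and intervals, and the boundedly many choices of classes.
\end{proof}

Put each label into $\Lambda_1$, $\Lambda_2$ or $\Lambda$, with probabilities $\rho_0$, $\rho_0$ and $h=1-2\rho_0$. Put each difference $x$ into $A$, $R$ or $\Gamma$. The probability of $A$ is $\rho_1$ for $x\leq0.8m$ and $0$ otherwise. The probability of $R$ is $\rho_2$ for $x\leq0.6m$ and $0$ otherwise. Let $g(x)$ be the probability of $\Gamma$. If $G$ has a vertex of odd degree, fix one and call it $v_*$.

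\subsection{The largest differences}

\begin{Lemma}\label{lem:top}
Let $M=\lfloor\rho_2m\rfloor$. With probability at least $1/2$, there are integers $L\in[m-2M,m-M]$ and $y_0\in[0,M]$ and an injective labeling of at most $2M$ vertices, all at distance at least $5$ from $v_*$, such that:
\begin{enumerate}
\item[$(1)$] the edges between labeled vertices have distinct differences, consisting of $L+1,\ldots,m$ and some elements of $A$;
\item[$(2)$] every used label in $[y_0,\,y_0+L+M/\ell-1]$ belongs to $\Lambda_1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $G$ is connected and has bounded degree, we can choose $M$ geodesic paths with $2\ell$ vertices each, at distance at least $\ell$ from each other and from $v_*$. List their vertices, path after path, as $z_0,z_1,\ldots$. Call $k$ an \emph{anchor} if $5\mid k$ and $z_{k-2},\ldots,z_{k+2}$ lie on one path. For each anchor choose a neighbor $w_k$ of $z_k$ off the path. It exists because $\deg z_k\geq3$. As the paths are geodesic, the $w_k$ are distinct and pairwise nonadjacent. Moreover, if $z_{k'}$ is the first neighbor of $w_k$ in the list, then $k-2\leq k'\leq k$, and its only other possible neighbors in the list are $z_{k'+1}$ and $z_{k'+2}$.

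Say that label $a$ is \emph{left} of \emph{depth} $a$, and label $m-a$ is \emph{right} of depth $a$. The vertex $z_k$ will receive a depth $a_k$, on the left for even $k$ and on the right for odd $k$. We maintain a counter $x$ such that the depth sums on the edges between left and right vertices are $0,1,\ldots,x-1$, once each. These edges have differences $m,\ldots,m-x+1$.

Start with $a_0=x=0$. If $z_k$ is the last labeled vertex of the list, \emph{propose} depth $x-a_k$ for $z_{k+1}$. If that label is unused, assign it. This increases $x$ by one, unless $z_{k+1}$ starts a new path. If the label is used, perform a repair instead.

A \emph{repair} chooses an anchor $k\leq x/4$ such that $w_k$ is unlabeled, $a_{k'+2}=a_{k'}+1$, and:
\begin{enumerate}
\item[(a)] the label of depth $x-a_{k'}$ on the side opposite to $z_{k'}$ is an unused element of $\Lambda_1$;
\item[(b)] the difference $x-a_{k'}-a_{k'+1}$ is an unused element of $A$.
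\end{enumerate}
It gives the label in (a) to $w_k$. This creates the sum $x$, possibly the sum $x+1$, and possibly the difference in (b). Thus $x$ increases by one or two. As soon as $x\geq M$, we stop making proposals, and perform only repairs until $x\geq M+M/\ell$.

\emph{The number of repairs.} We bound this for as long as the repairs succeed. The first one occurs at $x=2\ell-1$. The number $a_{k+1}-a_{k-1}$ is the change in $x$ between the times when $z_k$ and $z_{k+1}$ are labeled. It lies between $1$ and $1+2r$, where $r$ repairs take place in between. So, after $N$ repairs in the first phase, the last labeled vertex $z_k$ satisfies
\begin{equation}\label{eq:depth}
\lfloor k/2\rfloor\leq a_k\leq k/2+2N,\qquad k-1\leq x\leq k+2N.
\end{equation}
The proposals on each side never decrease, and they strictly increase after a repair. Hence each rejection is caused by the start of a new path or by some $w_k$, and each such cause acts at most once.

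Let $N(x)$ count the repairs begun at counter values at most $x$. We claim by induction that $N(x)\leq5x/\ell$ in the first phase. Indeed, by \eqref{eq:depth} and the induction hypothesis, all proposals up to a value $x\geq\ell$ are at most $0.55x$. A repair at value $x'$ uses a depth of at least $0.8x'$. So only repairs with $x'\leq0.8x$ can have caused a rejection, and
$$N(x)\leq x/\ell+N(0.8x)\leq5x/\ell.$$
In both phases we therefore have $N(x)\leq7x/\ell$. In particular, $z_k$ is labeled for all $k\leq x/4+2$ whenever a repair is needed.

\emph{Repairs are possible.} Fix $\ell\leq x\leq2M$ and a possible sequence $(a_k)_{k\leq x/4+2}$. The numbers $a_{k+2}-a_k-1$ are nonnegative and sum to at most $14x/\ell$. Since $1/\ell\ll\rho_1$, there are at most $\exp(\rho_0\rho_1x/400)$ such sequences. There are at least $x/25$ anchors $k\leq x/4$, and different anchors concern different labels and different differences in (a) and (b). By Chernoff's inequality, at least $\rho_0\rho_1x/50$ of them have their label in $\Lambda_1$ and their difference in $A$, except with probability at most $\exp(-\rho_0\rho_1x/200)$. With probability at least $1/2$, this holds for all $x$ and all sequences. The other requirements exclude at most $4N(x)\leq28x/\ell$ anchors, so every repair succeeds.

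At the end put $L=m-x$, and let $y_0$ be one more than the largest left depth of a vertex $z_k$. The largest left and right depths of these vertices sum to at most $M-1$, which gives (2).
\end{proof}

Fix an outcome for which Lemmas \ref{lem:typical} and \ref{lem:top} both hold, together with this partial labeling.

\subsection{The absorber}\label{sec:absorber}

Call a vertex \emph{fresh} if it is at distance at least $5$ from all vertices labeled or set aside so far. Let $d$ be a degree shared by at least $n/\Delta$ vertices. Only $O(\rho_1m)$ vertices are used in this subsection, so a fresh vertex of degree $d$ is always available.

\medskip\noindent\textbf{Step 1: vertices kept for the end.}
Set aside $v_*$, if it exists, and $t=\lfloor\rho_3m\rfloor$ fresh vertices. These are the \emph{adjusting vertices}. For each of them put $\mathrm{od}(v)=\lceil\deg(v)/2\rceil-1$. Next choose $\lfloor\rho_4m\rfloor$ \emph{reserve edges}, each with a fresh end, and set aside their ends and all neighbors of their ends. Let $W$ consist of all vertices set aside, and let $j$ be the number of edges meeting $W$. Put
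$$j_1=\sum_{v\text{ adjusting}}\mathrm{od}(v)+\lfloor t/2\rfloor,\qquad j_0=j-j_1.$$
Both numbers are nonnegative and $O(\rho_3m)$.

In Steps 2 and 3 we choose integer parameters one at a time, each from an interval of length at least $m/100$. Each choice requires at most $s$ labels and differences, given by distinct functions of the parameter, to lie in $\Lambda_1$ and $A$ respectively. Absolute values are removed by passing to a subinterval on which all signs are constant. By Lemma \ref{lem:typical} there are $\Omega(\rho_1^sm)$ suitable values. Only $O(\rho_2m)$ labels and differences are taken in total. Thus we can always make the new labels and differences distinct and previously untaken, and can avoid $O(\rho_2m)$ further values. We refer to this as choosing \emph{greedily}.

\medskip\noindent\textbf{Step 2: selectors.}
For a set $S$ of differences, an \emph{$S$-selector} is a set of vertices with several labelings, called \emph{states}, and a set $D\subseteq A\setminus S$ of \emph{private} differences. For each $a\in S$, some state gives the edges inside the selector exactly the differences $D\cup\{a\}$, once each. The states differ only on \emph{movable} vertices, whose neighbors all belong to the selector. The set $D$ and the labels of all states count as taken.

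\begin{Lemma}\label{lem:selector}
Let $S\subseteq[1,0.6m]$ be a nonempty set of at most $100$ taken differences of the same parity. Then we can add an $S$-selector using $O(1)$ new vertices, labels and differences. It has no edges to other labeled vertices or to $W$.
\end{Lemma}

\begin{proof}
All labels below lie in $[0.1m,0.9m]$, so all differences are at most $0.8m$.

(i) Let $c<c+2b\leq0.7m$, and suppose that $c+b\in A$ has been taken for this purpose. We build a $\{c,c+2b\}$-selector. Take fresh vertices $v_0,\ldots,v_d$ of degree $d$, and name the neighbors of $v_i$ as $v_{ik}$, $k\neq i$. The label of $v_i$ will be $x_i$ in state $0$ and $x_i+b$ in state $1$, where $x_i+b\in[0.8m,0.85m]$. Give $v_{01}$ the label $x_0-c$ and $v_{10}$ the label $x_1-c-b$, choosing the $x_i$ greedily. The edges $v_0v_{01}$ and $v_1v_{10}$ have differences $c,c+b$ in state $0$, and $c+b,c+2b$ in state $1$.

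For every other pair $i<k$, choose $y\in[1,0.05m]$ greedily, and give $v_{ik}$ the label $x_i-y$ and $v_{ki}$ the label $x_k+b+y$. The edges $v_iv_{ik}$ and $v_kv_{ki}$ have the differences $y$ and $y+b$ in both states. Any further new edge joins two neighbors of $v_i$ or two neighbors of $v_k$. Its difference is $|y+a-x_i|$ or $|y+x_k+b-a'|$, where $a$ or $a'$ is an earlier label.

We check that these functions of $y$ are distinct. The constants $a-x_i$ and $x_k+b-a'$ differ from $0$ and $b$, since labels are distinct. They also differ from each other. Indeed, $|a-x_i|$ is a difference at $v_i$ in state $0$, and $|x_k+b-a'|$ is a difference at $v_k$ in state $1$, and these were taken for different pairs of indices.

(ii) Let $c\neq c'$ have the same parity and be at most $0.7m$. Choose $z\leq0.7m$ of that parity greedily, with $z,(c+z)/2,(c'+z)/2\in A$. By (i), build a $\{c,z\}$-selector and a $\{z,c'\}$-selector. Together they form a $\{c,c'\}$-selector in which $z$ is private.

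(iii) Let $c_1,\ldots,c_r\leq0.7m$ be distinct and of the same parity. The selectors for the consecutive pairs $\{c_i,c_{i+1}\}$ can select all of $c_1,\ldots,c_r$ except any prescribed one, each once. Call their union a \emph{chain} on this set.

(iv) Take a fresh vertex $v$ with neighbors $u_1,\ldots,u_d$. Greedily give $u_1$ a label $x\in[0.2m,0.25m]$, and take the labels $x+a$, $a\in S$, for $v$. For $i=2,\ldots,d$, give $u_i$ the label $x-y_i$, where $y_i\in[1,0.05m]$ is chosen greedily with $S+y_i\subseteq A$. With $y_1=0$, edges among the $u_i$ have differences $|y_i-y_k|$, so again the functions of $y_i$ are distinct. Add a chain on each $S+y_i$, $i\geq2$. When $v$ has label $x+a$, the edge $vu_1$ has difference $a$, the edge $vu_i$ has difference $a+y_i$, and its chain supplies the rest of $S+y_i$.
\end{proof}

For $i=0,1$, let $R_i$ be the set of elements of $R$ congruent to $i$ modulo $2$, and put $k_i=|R_i|-j_i$. Then $j_i\leq k_i=\Theta(\rho_2m)$. Take a set $Y_i$ of $2k_i$ untaken elements of $A\cap[1,0.6m]$ of the same parity, and count $R$ as taken. Apply Lemma \ref{lem:template} with $k=k_i$. Identify $Y$ with $Y_i$, identify $k_i+j_i$ vertices of $Z$ with $R_i$, and delete the rest of $Z$. For each vertex of $X$, build a selector for its neighborhood. This gives the following property.
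\begin{enumerate}
\item[$(\ast)$] After any $j_0$ elements of $R_0$ and any $j_1$ elements of $R_1$ are removed, the selectors can select exactly $Y_0\cup Y_1$ and the rest of $R$, each element once.
\end{enumerate}

\noindent\textbf{Step 3: a buffer.}
Consider the unlabeled vertices outside $W$ that are now adjacent to a labeled vertex or to $W$. Label them greedily in $[0.4m,0.6m]$, with all new differences in $A$. Prescribe parities so that each adjusting vertex $v$ has exactly $\mathrm{od}(v)$ neighbors with odd labels. Also record $|f(u)-f(u')|$ whenever two vertices of this step are at distance at most two in $G$. At each choice, avoid producing a number recorded earlier.

\medskip\noindent\textbf{Step 4: the rest of $A$.}
For each untaken $a\in A$, choose an edge with a fresh end, and give its ends untaken labels $x,x+a\in\Lambda_1$ with $x\in[0.05m,0.15m]$. There are at least $\rho_0^2m/20$ values of $x$ with $x,x+a\in\Lambda_1$, and only $O(\rho_1m)$ are excluded.

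\medskip
Let $U$ consist of $W$ and all labeled vertices, so $|U|\leq\eps m$. Every vertex of $U$ with a neighbor outside $U$ was labeled in Step 3 or 4, and has a fixed label in $[0.05m,0.95m]$. Those steps also give the following property of the partial labeling $f$, which we shall maintain.
\begin{enumerate}
\item[$(\ast\ast)$] Each integer equals $|f(u)-f(u')|$ for only $O(\sqrt m)$ pairs of distinct labeled vertices $u,u'$ with a common neighbor outside $U$.
\end{enumerate}
The labeled vertices span $(m-L)+|A|+|R|-j$ edges, and the $j$ edges meeting $W$ lie inside $U$. Thus the number of edges not contained in $U$ is
\begin{equation}\label{eq:count}
m'=L-|A|-|R|=|\Gamma\cap[L]|.
\end{equation}

\subsection{Labeling nearly all vertices}

The next lemma plays the role of a rainbow blow-up lemma (compare \cite{EGJ}), with some vertices labeled in advance. Let $J=[y_0,y_0+L]$. No label in $\Lambda\cap J$ and no difference in $\Gamma\cap[L]$ has been used.

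\begin{Lemma}\label{lem:bulk}
All but $O(\tau m)$ vertices outside $U$ can be given distinct labels in $\Lambda\cap J$ so that the new differences are distinct elements of $\Gamma\cap[L]$.
\end{Lemma}

\begin{proof}
Apply flexibility after rescaling $J$ to $[0,1]$. Take $p(x)$ proportional to $g(Lx)$, and let $\phi_0$ record the labels of those vertices of $U$ that have a neighbor outside $U$. By \eqref{eq:count} and Lemma \ref{lem:typical}, $m'=\int_0^Lg+o(m)$. Scaling back, we obtain positions $\psi(v)\in J$ such that every interval $I\subseteq[0,m]$ contains at most $\int_Ig+2\eta m$ lengths of edges not contained in $U$, and at most $h|I|+\eta m$ positions of vertices outside $U$.

Partition $V\setminus U$ into $V_1,\ldots,V_r$, where $r=\Delta^2+1$, so that vertices in the same class are at distance at least $3$. Let $E_i$ be the set of edges from $V_i$ to $U\cup V_1\cup\cdots\cup V_{i-1}$. We shall label $V_i$ in round $i$. To \emph{discard} a vertex of $V_i$ means to leave it unlabeled and to remove its edges from $E_i$.

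\emph{Choice of scale.} Let $\mathcal P_a$ be the partition of $[0,m]$ into $5\tau^{-(r+1)a}$ equal intervals, for $1\leq a\leq8r\tau^{-2}+2$. As $\eta\ll\tau$, the counts above are at most $(1+\tau)g|I|$ and $(1+\tau)h|I|$ on every such interval $I$. For each $i$, form the two step functions on $\mathcal P_a$ that give, per unit length, the number of lengths from $E_i$ and the number of positions from $V_i$.

The sum of the mean squares of these $2r$ functions is at most $8r$, and its increase from $a$ to $a+1$ is the sum of the mean squares of their changes. So for some $a$, each function changes by at most $\tau$ in mean absolute value. Call the intervals of $\mathcal P_a$ \emph{cells}, let $\Omega$ be their length, and call those of $\mathcal P_{a+1}$ \emph{subcells}. Write the step functions on the cells as $(1+\tau)g_i$ and $(1+\tau)h_i$. Then $\sum_ig_i\leq g$ and $\sum_ih_i\leq h$. After discarding $O(\tau m)$ vertices, each subcell $F$ contains at most $(1+\tau)g_i|F|$ lengths from $E_i$ and at most $(1+\tau)h_i|F|$ positions from $V_i$.

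Also discard $v\in V_i$ if its position is within $3\tau\Omega$ of an end of a cell, or lies in a cell where $h_i<\tau$, or lies in a cell containing an end of $J$. Do the same if the length of one of its edges in $E_i$ is within $3\tau\Omega$ of an end of a cell, or lies in a cell where $g_i<\tau$, or lies in the cell containing $L$. This discards $O(\tau m)$ further vertices.

Choose disjoint random subsets $\Gamma^i\subseteq\Gamma$ and $\Lambda^i\subseteq\Lambda$, assigning elements independently with probabilities $g_i/g$ and $h_i/h$. Apply Lemma \ref{lem:typical} to this choice, and combine it with its conclusion for the original choice. We may then assume that distinct tests for membership in $\Gamma^i$ and $\Lambda^i$, each staying within one cell, are passed with the product frequencies given by $g_i$ and $h_i$, up to an error of $o(m)$ in the count.

\emph{Round $i$.} Put $\omega_i=\tau^{r+1-i}\Omega$, and let $I_v$ be the set of integers within $\omega_i$ of $\psi(v)$. A vertex $v\in V_i$ will be labeled in $I_v$. Its labeled neighbors are thus within $\tau\omega_i$ of their positions. Hence, for a labeled neighbor $u$, all the numbers $|x-f(u)|$, $x\in I_v$, lie in one cell. Split $V_i$ into $O(\sqrt m)$ groups of size at most $\sqrt m$.

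We define a hypergraph. It has an edge for each remaining $v\in V_i$ and each $x\in I_v\cap\Lambda^i$ whose differences to the labeled neighbors of $v$ are distinct elements of $\Gamma^i$. This edge consists of $v$, the label $x$, those differences, and the auxiliary points
$$(\text{group of }v,\ |x-f(w)|)$$
for the labeled vertices $w$ that share with $v$ a neighbor outside $U$. Its weight is
$$\Big(2\omega_i\,h_i(x)\prod_ug_i(|x-f(u)|)\Big)^{-1}=O_\tau(1/m),$$
where $u$ runs over the labeled neighbors of $v$. A matching extends the labeling without repeated labels or differences, and the auxiliary points preserve $(\ast\ast)$.

Each $v$ has load $1+o(1)$, and each auxiliary point has load $O_\tau(m^{-1/2})$. Every pair of points has load $O_\tau(m^{-1/2})$. Indeed, a vertex together with a label or a difference lies in $O(1)$ edges. The same holds for a label together with a difference, since they determine the label of a neighbor up to two choices. Two differences $b,b'$ force $|f(u)-f(u')|\in\{b+b',|b-b'|\}$ for two neighbors of $v$, so $(\ast\ast)$ applies.

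Now consider the load of a difference $b$. For $e=uv\in E_i$ with $u$ labeled, let $I_e=\{|x-f(u)|:x\in I_v\}$. On this interval $x=f(u)\pm b$ with a fixed sign. Put
$$\Pi_e(b)=\frac{1_{\Lambda^i}(x)}{h_i(x)}\prod_{u'\neq u}\frac{1_{\Gamma^i}(|x-f(u')|)}{g_i(|x-f(u')|)},$$
where $u'$ runs over the other labeled neighbors of $v$. The load of $b$ is at most
$$\frac1{2\omega_ig_i(b)}\sum_{e:\,b\in I_e}\Pi_e(b).$$
If $b\in I_e$, then the length of $e$ is within $(1+\tau)\omega_i$ of $b$. Subcells have length at most $\tau\omega_i$, so the sum has at most $2(1+4\tau)\omega_ig_i(b)$ terms.

The tests in $\Pi_e$ and $\Pi_{\tilde e}$ are distinct unless $u=\tilde u$, or $|f(u)-f(u')|=|f(\tilde u)-f(\tilde u')|$ for some of the neighbors involved. By $(\ast\ast)$ there are only $O(m^{3/2})$ such exceptional pairs $e,\tilde e$. For all other pairs, expanding the product gives
$$\sum_{b\in I_e\cap I_{\tilde e}}(\Pi_e(b)-1)(\Pi_{\tilde e}(b)-1)=o(m).$$
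It follows that $\sum_b\big(\sum_{e:\,b\in I_e}(\Pi_e(b)-1)\big)^2=o(m^3)$. So all but $o(m)$ differences have load at most $1+5\tau$.

The same computation applies to a label $x$. It lies in at most $2(1+4\tau)\omega_ih_i(x)$ intervals $I_v$, and the tests on $|x-f(u)|$ for different $v$ are distinct because vertices of $V_i$ have no common neighbor.

All loads are $O_\tau(1)$, so deleting the points of load greater than $1+5\tau$ loses total weight $o(m)$. Divide the weights by $1+5\tau$ and apply Lemma \ref{lem:kahn}. The resulting matching labels all but $O(\tau m)$ vertices of $V_i$. After $r$ rounds the lemma follows.
\end{proof}

\subsection{Completing the labeling}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Apply Lemma \ref{lem:bulk}, and suppose that $e$ edges meet the vertices outside $U$ that remain unlabeled. Then $e=O(\tau m)$. By \eqref{eq:count}, exactly $e$ elements of $\Gamma\cap[L]$ are unused. For each such element $b$, give the ends of a reserve edge unused labels $x,x+b\in\Lambda_2$, with $x\in[y_0,y_0+M/\ell-1]$. Lemma \ref{lem:typical} provides at least $\rho_0^2M/(2\ell)$ candidates. By Lemma \ref{lem:top}(2), only $O(\tau m)$ of them are excluded. The other neighbors of these ends are still unlabeled, so no other difference arises.

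Exactly $j$ edges now lack a difference. We label the remaining $O(\rho_3m)$ vertices one at a time in $\Lambda_2\cap[0.4m,0.6m]$, leaving the adjusting vertices until last. None of these vertices is adjacent to a movable vertex. We require all new differences to be distinct unused elements of $R$. For either parity of the label, Lemma \ref{lem:typical} gives $\Omega(\rho_2^{\Delta+1}m)$ candidates, of which $O(\rho_3m)$ are excluded. So this is possible with any prescribed parities.

It remains to make exactly $j_1$ of these $j$ differences odd. Suppose that $b_1$ odd ones arise before the adjusting vertices are labeled. Then $b_1=O(\rho_4m)$. An adjusting vertex $v$ contributes $\mathrm{od}(v)$ odd differences if its label is even. An odd label increases this by $1$ if $\deg v$ is odd, and by $2$ if $\deg v$ is even. We need the total increase
$$b_2=\lfloor t/2\rfloor-b_1\in[0,t].$$
If $v_*$ exists, every increase in this range can be obtained.

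Otherwise all degrees are even, and every even increase in this range can be obtained. Give the adjusting vertices even labels and put the selectors in any state provided by $(\ast)$. The number of edges of $G$ with odd difference is then
$$\big(\lceil m/2\rceil-j_1\big)+b_1+\sum_{v\text{ adjusting}}\mathrm{od}(v)=\lceil m/2\rceil-b_2.$$
These edges form a cut, so their number is even. By Rosa's condition $\lceil m/2\rceil$ is even. Hence $b_2$ is even, as required.

We have now used exactly $j_0$ elements of $R_0$ and $j_1$ elements of $R_1$. Choose the states of the selectors according to $(\ast)$. Every element of $[m]$ then occurs exactly once as a difference, and all labels are distinct.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Polyhedra}

\begin{Theorem}
Fix $\Delta$, and let $G$ be a sufficiently large connected planar graph with all degrees between $3$ and $\Delta$.
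\begin{enumerate}
\item[$(1)$] If $G$ is $3$-regular or $5$-regular, then $G$ is graceful.
\item[$(2)$] If $G$ is triangle-free, then $G$ is graceful if and only if it satisfies Rosa's condition.
\item[$(3)$] If $G$ is a triangulation, then $G$ is graceful if and only if it has a vertex of odd degree or $n\equiv2,3\pmod4$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Apply Theorem \ref{thm:planar}. The cubic and triangle-free cases are $3$-colorable by the theorems of Brooks and Gr\"otzsch. In the other cases the average degree is at least $5$, and a triangulation has $m=3n-6$.
\end{proof}

\subsection{Generalized Petersen graphs and toroidal grids}

Partial results on these families appear in \cite{JR,Vietri}.

\begin{Theorem}
All but finitely many generalized Petersen graphs are graceful. For $a,b\geq3$ with $ab$ sufficiently large, the toroidal grid $C_a\square C_b$ is graceful if and only if $ab$ is even.
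\end{Theorem}

\begin{proof}
These graphs are connected and $3$-colorable, and a ball of radius $r$ in any of their subgraphs has $O(r^2)$ vertices. So, for each $\eta>0$, every vertex of such a subgraph is the center of a ball $B$ of bounded radius with at most $\eta|B|$ edges leaving it. Repeatedly removing such balls shows that both classes are hyperfinite. Apply Theorem \ref{thm:hyper} and Proposition \ref{prop:rosa}, noting that $C_a\square C_b$ is $4$-regular with $2ab$ edges.
\end{proof}

\section{Concluding remarks}\label{sec:end}

Some hypothesis on real labelings is needed in Theorem \ref{thm:transfer}. This follows from the classical exponential sum argument for difference bases (cf.\ \cite{Leech}). If $f$ is graceful and $\vartheta=3\pi/(2m)$, then
$$\sum_{uv\in E}\cos\big(\vartheta(f(u)-f(v))\big)=-\Big(\frac2{3\pi}+o(1)\Big)m<-0.21m$$
for large $m$. The $15$ edges of a $K_6$ contribute at least $-3$. Hence a long chain of copies of $K_6$, with consecutive copies sharing a vertex, is not graceful, and Theorem \ref{thm:hyper} fails for $6$-colorable graphs. For a $d$-regular graph with least eigenvalue $\lambda_{\min}$, the sum is at least $\lambda_{\min}m/d$. Almost all $d$-regular graphs have $\lambda_{\min}\geq-2\sqrt{d-1}-o(1)$ \cite{Friedman}. Thus, in contrast with Theorem \ref{thm:cubic}, almost no $d$-regular graph is graceful for fixed $d\geq100$.

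We have not proved Conjecture \ref{conj:cubic} in full, even for large graphs. Our results leave open the cubic graphs that combine expansion with many short odd cycles, such as those obtained from an expander by replacing each vertex with a triangle. They also leave open the $4$-chromatic planar graphs of average degree at most $4+o(1)$. For minimum degree at least three and bounded maximum degree, Theorem \ref{thm:transfer} shows that suitable real labelings would settle both cases for large orders. Finally, the bounds on $n$ given by our proofs are very large, and we have not computed them.

\end{document}
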